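\documentclass[a4paper,11pt]{article}
\usepackage{fullpage}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Oh}{\mathcal{O}}
\newcommand{\tOh}{\tilde{\mathcal{O}}}
\newcommand{\eps}{\epsilon}
\newcommand{\lis}{\operatorname{lis}}
\newcommand{\pos}{\operatorname{pos}}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}

\title{Faster Fully Dynamic LIS and a Polynomial Lower Bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study maintaining the longest increasing subsequence (LIS) of an array under insertions and deletions. Gawrychowski and Janczewski [STOC 2021] maintain a $(1+\eps)$-approximation in $\Oh(\eps^{-5}\log^{11}n)$ worst-case time per update. We reduce this to $\Oh(\eps^{-2}\log^4 n\cdot\log^6(\eps^{-1}\log n))$, deterministically and with the same queries. For very small $\eps$, we give a deterministic exact algorithm with worst-case update time $\Oh(\sqrt n\log^3 n)$, improving on the randomised $\tOh(n^{2/3})$ bound of Kociumaka and Seddighin [STOC 2021].

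We also show that a polynomial dependence on $1/\eps$ is necessary. Under the OMv conjecture, the exponent of $1/\eps$ is at least $1/3$, and exact LIS requires $n^{1/5-o(1)}$ time per operation. This holds even if we only ask for the length of LIS of the whole array, for which no superlogarithmic lower bound was known.
\end{abstract}

\section{Introduction}

An increasing subsequence of an array $(a_1,\ldots,a_n)$ is given by indices $i_1<\ldots<i_L$ with $a_{i_1}<\ldots<a_{i_L}$. The largest possible $L$ can be found in $\Oh(n\log n)$ time, which is optimal in the comparison model~\cite{Fre}. In the fully dynamic problem, elements are inserted and deleted at arbitrary positions, and we maintain either $L$ or its $(1+\eps)$-approximation, meaning a number between $L/(1+\eps)$ and $L$.

\paragraph{Dynamic algorithms.}
Chen, Chu and Pinsker~\cite{CCP} maintain $L$ exactly in $\Oh(L\log(n/L))$ time per update. Mitzenmacher and Seddighin~\cite{MS} obtained a constant approximation with arbitrarily small polynomial update time. Kociumaka and Seddighin~\cite{KS} gave a $(1+o(1))$-approximation in $n^{o(1)}$ time and a randomised exact algorithm working in $\Oh(n^{2/3}\log^4n)$ time. Gawrychowski and Janczewski~\cite{GJ} achieved a $(1+\eps)$-approximation in $\Oh(\eps^{-5}\log^{11}n)$ worst-case time, and applied it to Erd\H{o}s-Szekeres partitioning. Their structure was later used to approximate the longest common subsequence~\cite{BGK}. To the best of our knowledge, neither of the last two update times has been improved.

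\paragraph{Lower bounds.}
It was noted in~\cite{GJ} that no lower bound above $\Omega(\log n)$ is known for exact dynamic LIS. Polynomial conditional bounds were then shown for two more general problems, with weights and with subarray queries~\cite{GJ2}. The latter bound assumes the Online Matrix-Vector (OMv) conjecture~\cite{HKNS}: for no constant $\gamma>0$ can a bounded-error randomised algorithm, given an $m\times m$ Boolean matrix, multiply it by $m$ vectors arriving online in $\Oh(m^{3-\gamma})$ total time. This conjecture is not affected by the recent refutation of the APSP and 3SUM hypotheses~\cite{AVW}.

\paragraph{Our results.}
Our algorithms work in the Word RAM model and access the elements only by comparisons. The main result is the following.

\begin{theorem}\label{th:main}
For any $\eps\in(0,1]$, there is a deterministic algorithm maintaining a $(1+\eps)$-approximation of LIS under insertions and deletions in worst-case time
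\[
\Oh\bigl(\eps^{-2}\log^4 n\cdot\log^6(\eps^{-1}\log n)\bigr).
\]
For any subarray, it returns a $(1+\eps)$-approximation $z$ of its LIS in $\Oh(\log n\cdot\log(\eps^{-1}\log n))$ time, and an increasing subsequence of length $z$ in $\Oh(z)$ additional time.
\end{theorem}

For constant $\eps$, this replaces $\log^{11}n$ by $\log^{4+o(1)}n$. When $\eps$ is very small, it is better not to approximate at all.

\begin{theorem}\label{th:exact}
There is a deterministic algorithm maintaining the exact length of LIS under insertions and deletions in $\Oh(\sqrt n\log^3n)$ worst-case time.
\end{theorem}

Thus, for every $\eps$, the length of LIS can be approximated in $\tOh(\min\{\eps^{-2},\sqrt n\})$ time per update, where $\tOh$ hides factors polynomial in $\log n$. The natural goal would be a bound polylogarithmic in both $n$ and $1/\eps$. We show that it would refute the OMv conjecture.

\begin{theorem}\label{th:lower}
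Assume the OMv conjecture and let $\gamma>0$ be a constant. No algorithm maintains the exact length of LIS of the whole array in $\Oh(n^{1/5-\gamma})$ time per operation. No algorithm, given $\eps$, maintains its $(1+\eps)$-approximation in $\eps^{-1/3+\gamma}\,n^{o(1)}$ time per operation. Both claims hold even with amortisation and randomisation.
\end{theorem}

Our upper and lower bounds do not match. Also, $\Oh(\eps^{-3}\log^3n)$ was suggested in~\cite{GJ} as a target requiring new ideas. We go below it in the exponent of $1/\eps$, but not in the exponent of $\log n$.

\paragraph{Overview of our approach.}
From~\cite{GJ} we take the recursion on the values, the covers of small depth stored at its nodes, and the idea of refreshing long chains only occasionally. In that paper, every node has a secondary recursion on the positions, and a cover is sparsified by running a greedy algorithm on all points of the candidate chains. We dispense with both.

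We store chains in persistent trees and sparsify them by exchanging the tails of two crossing chains. This exchange is the standard reason why LIS in subarrays has the Monge property (see~\cite{Tis,GGK}). Approximate lengths do not have this property, and applying it to them regardless would multiply the error at every level of the recursion. However, any violation lets us actually construct a longer chain. The stored chains are already nearly optimal, so this can happen only a few times. Afterwards, monotone matrix searching~\cite{SMAWK} applies and the errors merely add up.

Instead of a secondary recursion, a node recomputes only the chains that pass over the updated position. This may increase the depth of its covers elsewhere, so it also recomputes them at the deepest position. The analysis adapts the zeroing game of Dietz and Sleator~\cite{DS}.

The exact algorithm cuts the array into $\sqrt n$ blocks. An update changes the dynamic programming table at each block boundary by one on a single interval. We push this interval through a block in polylogarithmic time, using an envelope tree in the style of Overmars and van Leeuwen~\cite{OvL}. The lower bound uses grids with decreasing weights, as in~\cite{AD,GJ2}. There, a subarray or distance query selects a row of the matrix. We select it by changing one parameter shared by many grids, which makes the change cheap enough to be done with updates.

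\paragraph{Organisation of the paper.}
Section~\ref{sec:prel} fixes the notation. Section~\ref{sec:tables} develops the operations on chains, Section~\ref{sec:covers} applies them to covers, and Section~\ref{sec:dynamic} completes the proof of Theorem~\ref{th:main}. Theorems~\ref{th:exact} and~\ref{th:lower} are proved in Sections~\ref{sec:exact} and~\ref{sec:lower}.

\section{Preliminaries}\label{sec:prel}

By standard global rebuilding~\cite{Ove}, it suffices to handle $N$ updates to an initially empty array, with worst-case time expressed in terms of $N$. We may assume $\eps\ge1/N$, as then an integer approximation is already exact. We set $r=\Theta(\eps^{-1}\log N)$ with a sufficiently large constant, so $\log N\le r$ and $\log r=\Oh(\log N)$.

An element is a \emph{point} $p$ with a position $\pos(p)$ and a value. Of two equal elements, the later one is considered lower. A \emph{chain} is a sequence of points increasing in both position and value. Every point has a left and a right \emph{cut}, placed immediately before and after it, and nothing is ever inserted between a point and its cuts. Points and cuts are kept in an order-maintenance structure~\cite{DS}, so their positions are compared in constant time. Deleted points stay in this structure, and the other points are called \emph{live}. A balanced search tree (BST) translates indices to live points in $\Oh(\log N)$ time.

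A \emph{window} is a closed interval $[a,b]$ between cuts $a\le b$. A window containing a point also contains its cuts. For a set of points $Q$, $\lis_Q(I)$ is the length of the longest chain of $Q$ in the window $I$. A \emph{segment} is a window together with a chain lying in it. For a set of segments $\mathcal S$, we write $\mathcal S(I)$ for the largest length of a chain of a segment whose window is contained in $I$, or $0$ if there is none.

Chains and lists of segments are stored in persistent BSTs with subtree sizes. They can be searched, split and concatenated in logarithmic time without destroying the originals.

\section{Tables and Uncrossing}\label{sec:tables}

In this section we fix a cut $x$ and a power of two $k\le 2N$, called the \emph{scale}. All chains have at most $k$ points, and the windows of all segments contain $x$. Let
\[
\Delta=k/r,\qquad \theta=\Delta/\log^3r,\qquad \Lambda=\log(rk).
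\]

\begin{lemma}[Exchange]\label{lem:exchange}
Let $\gamma$ and $\gamma'$ be chains in arbitrary windows $[a,b]$ and $[a',b']$, where $a\le a'\le b'\le b$. In $\Oh(\Lambda^2)$ time we can form, from their points, chains $\gamma_1$ in $[a,b']$ and $\gamma_2$ in $[a',b]$ with $|\gamma_1|+|\gamma_2|\ge|\gamma|+|\gamma'|$.
\end{lemma}
\begin{proof}
Let $\gamma=(p_1,\ldots,p_m)$. Add a sentinel $p_0$ at position $a$, and a sentinel $p_{m+1}$ at position $b$ with value $+\infty$. For $1\le i\le m+1$, let $q_i$ be the last point of $\gamma'$ lower than $p_i$, or a sentinel at position $a'$ if there is none. Call $i$ good if $\pos(q_i)\le\pos(p_i)$. As $m+1$ is good, binary search finds $i$ such that $i+1$ is good, while $i$ is zero or not good. Then $q=q_{i+1}$ satisfies $\pos(p_i)\le\pos(q)\le\pos(p_{i+1})$.

Let $\gamma_1$ be $p_1,\ldots,p_i$ followed by the points of $\gamma'$ after $q$. Let $\gamma_2$ be the points of $\gamma'$ up to $q$ followed by $p_{i+1},\ldots,p_m$. Since $q$ is lower than $p_{i+1}$ and its successor in $\gamma'$ is not, these are chains in the required windows, and the total length is preserved. If one of them has more than $k$ points, we trim it to $k$ points and replace the other by $\gamma'$, which fits in both windows.
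\end{proof}

In Section~\ref{sec:dynamic} we also use a variant of the exchange that loses up to $\mu\le\theta/2$ points. The remaining proofs allow for this loss.

A \emph{table} $F$ has $\Oh(r)$ rows $x=a_0>a_1>\ldots$ and $\Oh(r)$ columns $x=b_0<b_1<\ldots$, all of them cuts. Its entry $F_{ij}$ is a possibly empty chain in $[a_i,b_j]$, of length $f_{ij}$. We treat a table as a set of segments, and call it \emph{monotone} if $f_{ij}=F([a_i,b_j])$ for all $i,j$.

\subsection{Sparsification}

\begin{lemma}\label{lem:sparse}
Given a set $\mathcal S$ of $M=r^{\Oh(1)}$ segments, in $\Oh(M\Lambda^2+r^2)$ time we can compute a monotone table $F$ on their points such that $F(I)\ge\mathcal S(I)-3\Delta$ for every window $I$.
\end{lemma}
\begin{proof}
We scan the segments by increasing right ends. We keep the current column $c$, initially $x$, and a reference chain $\rho$ in $[x,c]$, initially empty. For a segment with chain $\gamma$ and window $[a,b]$, we exchange $\gamma$ with $\rho$ and obtain $\gamma_1$ in $[a,c]$ and $\gamma_2$ in $[x,b]$. If $|\gamma_2|>|\rho|+\Delta$, we keep the segment and set $c=b$ and $\rho=\gamma_2$. This happens fewer than $r$ times, because $|\rho|\le k$. Otherwise $|\gamma_1|\ge|\gamma|-\Delta-\mu$, and we replace the segment by $\gamma_1$ with window $[a,c]$.

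Now all right ends are among at most $r$ columns. A symmetric scan reduces the left ends to at most $r$ rows without changing the right ends. Each segment has been replaced by one with a window inside the original and at most $2(\Delta+\mu)\le3\Delta$ fewer points. We put the segments in the table and take two-dimensional prefix maxima.
\end{proof}

\subsection{Restoring the Monge property}

We call a table \emph{uncrossed} if, for some $\xi=\Oh(\Delta/\log r)$,
\begin{equation}\label{eq:monge}
f_{ij}+f_{i'j'}\le f_{ij'}+f_{i'j}+\xi\qquad\text{for all } i\le i',\ j\le j'.
\end{equation}

\begin{lemma}\label{lem:uncross}
Let $F$ be a table on points from $Q$ with $f_{ij}\ge\min\{k,\lis_Q([a_i,b_j])\}-E$ for all $i,j$. In $\Oh(r^2(1+E/\theta)\Lambda^2)$ time we can make $F$ uncrossed by replacing some entries with longer chains of $Q$.
\end{lemma}
\begin{proof}
Call $f_{ij}+f_{i'j'}-f_{ij'}-f_{i'j}$ the defect of the rectangle $[i,i']\times[j,j']$. We consider only the $\Oh(r^2)$ dyadic rectangles, whose sides have the form $[p2^e,(p+1)2^e]$. While one of them has defect above $\theta$, we exchange $F_{i'j'}$ with $F_{ij}$. The two resulting chains fit the entries $(i',j)$ and $(i,j')$, and their total length exceeds $f_{i'j}+f_{ij'}+\theta/2$. So one of these entries can be lengthened by more than $\theta/4$. We replace it and recheck the $\Oh(\log^2r)$ dyadic rectangles having it as a corner.

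No entry can exceed $\min\{k,\lis_Q([a_i,b_j])\}$, so each is replaced at most $4E/\theta$ times. Defects are additive, and every rectangle splits into $\Oh(\log^2r)$ dyadic ones. Hence \eqref{eq:monge} finally holds with $\xi=\Oh(\theta\log^2r)$.
\end{proof}

\subsection{Extending a table}

A \emph{continuation} of $F$ is a triple $(j,b,\gamma)$, where $\gamma$ is a chain in $[b_j,b]$ whose points are higher than all points of $F$. It can be appended to any entry of column $j$. The next lemma nearly achieves the best of these concatenations without trying all of them.

\begin{lemma}\label{lem:extend}
Given an uncrossed table $F$ and $M=r^{\Oh(1)}$ continuations, in $\Oh((M+r^2)\Lambda^2)$ time we can compute a set $\mathcal H$ of $\Oh(r^2)$ segments on their points such that, for every row $i$ and every continuation $(j,b,\gamma)$,
\[
\mathcal H([a_i,b])\ge\min\{k,f_{ij}+|\gamma|\}-\Oh(\Delta).
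\]
\end{lemma}
\begin{proof}
We first reduce the number of distinct right ends. We scan the continuations by increasing $b$, recording some continuations on the way. We keep a reference continuation $(j^*,c,\rho)$, initially $(0,x,\emptyset)$, and record every reference that we use. A continuation $(j,b,\gamma)$ is processed as follows.
\begin{itemize}
\item Suppose $j\ge j^*$. If $f_{0j}+|\gamma|>f_{0j^*}+|\rho|+\Delta$, the continuation becomes the reference. Otherwise we discard it. By \eqref{eq:monge}, for every $i$,
\[
f_{ij^*}+|\rho|\ge f_{ij}+f_{0j^*}-f_{0j}+|\rho|-\xi\ge f_{ij}+|\gamma|-\Delta-\xi.
\]
\item Suppose $j<j^*$. We exchange $\gamma$ with $\rho$ and obtain $\gamma_1$ in $[b_j,c]$ and $\gamma_2$ in $[b_{j^*},b]$. If $|\gamma_2|>|\rho|+\Delta$, we record $(j,b,\gamma)$ and make $(j^*,b,\gamma_2)$ the reference. Otherwise we record $(j,c,\gamma_1)$, and $|\gamma_1|\ge|\gamma|-\Delta-\mu$.
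\end{itemize}
Each change of the reference increases $f_{0j^*}+|\rho|\le2k$ by more than $\Delta$. So the recorded continuations have $\Oh(r)$ distinct right ends, and using only them loses $\Oh(\Delta)$ in every row.

Fix one such right end $c$. Let $g_j$ be the largest length recorded with $j$ and $c$, omitting every $j$ with no record. For each row $i$ we want to nearly maximise $f_{ij}+g_j$. We find the best index $j_0$ for the middle row $i_0$ by a scan. Then we recurse on the rows $i>i_0$ with the indices $j\le j_0$, and on the rows $i<i_0$ with the indices $j\ge j_0$. For any excluded pair $(i,j)$, \eqref{eq:monge} and the choice of $j_0$ give
\[
f_{ij_0}+g_{j_0}\ge f_{ij}+g_j-\xi.
\]
The recursion therefore loses $\Oh(\xi\log r)=\Oh(\Delta)$ and takes $\Oh(r\log r)$ time. For each row $i$ we output the chosen concatenation, trimmed to $k$ points, with window $[a_i,c]$.
\end{proof}

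Reversing both orders gives the same statement for prepending lower chains on the left.

\section{Covers and Patches}\label{sec:covers}

We store all points, sorted by value, in the leaves of a tree of height $h=\Oh(\log N)$ and degree at most $40$. The leaves are on level $0$ and the root is on level $h$. Section~\ref{sec:dynamic} explains how to maintain the tree. We write $\lis_u$ for $\lis_Q$ when $Q$ is the set of live points below a node $u$.

The \emph{targets} are the numbers $t_1=1$ and $t_{i+1}=\lceil t_i/(1-1/r)\rceil$ not exceeding $N$. For an integer $1\le z\le N$, the largest target $t\le z$ satisfies $t>(1-1/r)z$. The targets in $(k/2,k]$ belong to scale $k$, and there are $\Oh(r)$ of them.

For every target $t$, a node $u$ stores a \emph{cover} $C(u,t)$. This is a list of segments in which no window contains another, so it is sorted by both ends at once. For $u$ on level $\ell$ and $t$ of scale $k$, we maintain the following properties, where $\beta=\Theta(1/r)$ is fixed below.
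\begin{enumerate}
\item[(C1)] Every chain in $C(u,t)$ has between $(1-\ell\beta)t$ and $k$ points. They are all below $u$, but some may be deleted.
\item[(C2)] Every window $I$ with $\lis_u(I)\ge t$ contains the window of a segment of $C(u,t)$.
\item[(C3)] Every cut lies in the windows of $\Oh(r^2\log N)$ segments from the covers of $u$ of scale $k$.
\end{enumerate}
A leaf with a live point stores just one segment, consisting of that point and its two cuts, in $C(u,1)$. The other covers of leaves are empty.

\begin{lemma}\label{lem:profile}
Let $u$ be a node on level $\ell\ge1$ whose children satisfy (C1)--(C3), and let $\alpha=1-(\ell-1)\beta$. Given $x$ and $k$, in $\Oh(r^6)$ time we can compute a monotone table $H$ on points below $u$ such that
\[
H(I)\ge\alpha\min\{k,\lis_u(I)\}-c_0\Delta
\]
for all windows $I$ containing $x$, where $c_0$ is an absolute constant. If the children's covers of scales up to $k$ contain only live points, then so does $H$, and the time is $\Oh(r^2\log N\cdot\log^3r\cdot\Lambda^2)$.
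\end{lemma}
\begin{proof}
We use only the targets in $[\Delta,k]$. There are $\Oh(r\log r)$ of them, in $\Oh(\log r)$ scales. Suppose that a child has a live chain of $z\le k$ points in some window. Either $z<2\Delta$, or one of these targets lies in $[z-\Delta,z]$. So, up to an additive $\Oh(\Delta)$, the child's covers offer a chain of length $\alpha z$ in that window.

Number the children by increasing values. For all $p\le q$, by increasing $q-p$, we compute a monotone table $H_{pq}$ on the points below children $p,\ldots,q$. It satisfies the claimed inequality for these points with additive error $\Oh((q-p+1)\Delta)$. As the degree is constant, the last table proves the inequality.

For $p=q$, we take from each considered cover of child $p$ the segments whose windows contain $x$. We add the nearest segment on either side of $x$, with its window extended to $x$. If a window containing $x$ contains any segment of the cover, it contains one of the chosen ones. By (C3) we have chosen $\Oh(r^2\log N\log r)$ segments, and we apply Lemma~\ref{lem:sparse} to them.

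For $p<q$, we uncross a copy of $H_{p,q-1}$ using Lemma~\ref{lem:uncross}. For each of its columns $b_j$, we create the empty continuation $(j,b_j,\emptyset)$, and one continuation from the first segment starting at or after $b_j$ in each considered cover of child $q$. Then we apply Lemma~\ref{lem:extend}. Symmetrically, we extend an uncrossed copy of $H_{p+1,q}$ to the left using child $p$. We obtain $H_{pq}$ by applying Lemma~\ref{lem:sparse} to the union of the two results.

To verify the inequality, take a live chain of at most $k$ points from children $p,\ldots,q$ in a window $[a,b]$ containing $x$. Suppose that its points from child $q$ are all to the right of $x$. Then for some cut $m\in[x,b]$, these $z_2$ points are in $[m,b]$ and the other $z_1$ points are in $[a,m]$. By induction, $H_{p,q-1}$ has an entry $(i,j)$ of length at least $\alpha z_1-\Oh((q-p)\Delta)$ with $a\le a_i$ and $b_j\le m$. Since $[m,b]\subseteq[b_j,b]$, some continuation of column $j$ ends at or before $b$ and has length at least $\alpha z_2-\Oh(\Delta)$. Lemmas~\ref{lem:extend} and~\ref{lem:sparse} lose a further $\Oh(\Delta)$. In the remaining case, a point of the chain from child $q$ is to the left of $x$. Then so are all its points from child $p$, and the symmetric argument applies.

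Everything except uncrossing takes $\Oh(r^2\log N\cdot\log r\cdot\Lambda^2)$ time. Lemma~\ref{lem:uncross} always applies with $E=k$, which gives $\Oh(r^3\log^3r\cdot\Lambda^2)=\Oh(r^6)$. If all points used are live, let $Q$ be the live points below the children of the table being uncrossed. The table is monotone and satisfies the inequality, so we may take $E=(1-\alpha)k+\Oh(\Delta)=\Oh(h\Delta)$. Then $E/\theta=\Oh(\log N\log^3r)$, which gives the second bound.
\end{proof}

\paragraph{Patches.}
We set $\beta=2(c_0+1)/r$. To \emph{patch} scale $k$ of $u$ at a cut $x$, we compute $H$ and do the following for each target $t$ of that scale.
\begin{enumerate}
\item Remove from $C(u,t)$ the segments whose windows contain $x$. They are contiguous in the list.
\item Among the entries of $H$ of length at least $(1-\ell\beta)t$, find those with minimal windows. As $H$ is monotone, they form a staircase that can be traced in $\Oh(r)$ time.
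\item Insert these entries, except for those whose windows contain the window of a remaining segment. It suffices to check the nearest remaining segment on each side of $x$.
\end{enumerate}
These steps take $\Oh(r+\log N)$ time per target and preserve (C1). Note that every stored segment was created by the last patch of its scale with a cut in its window.

\begin{lemma}\label{lem:patch}
Let $t$ be a target of scale $k$ and $I$ a window. Suppose that the last patch of scale $k$ with a cut in $I$ used a state of the children in which $\lis_u(I)\ge t-\Delta$. Then $I$ contains the window of a segment of $C(u,t)$.
\end{lemma}
\begin{proof}
Since $\Delta<2t/r$, that patch had $H(I)\ge\alpha t-(c_0+1)\Delta\ge(1-\ell\beta)t$. So it either inserted a segment inside $I$ or kept an older one inside $I$. Later patches have cuts outside $I$ and do not remove this segment.
\end{proof}

\paragraph{Bound on depth.}
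To ensure (C3), each scale of each node keeps a collection of intervals called \emph{arms}. A patch at $x$ destroys all arms containing $x$. It then creates the $\Oh(r)$ arms $[a_i,x]$ and $[x,b_j]$, for the rows and columns of $H$. The \emph{depth} of a cut is the number of arms containing it. Every patch requested by the algorithm is immediately followed by one \emph{balancing patch} at a cut of maximum depth.

\begin{lemma}\label{lem:depth}
During $\Oh(N\log N)$ patches, the depth of every cut is $\Oh(r\log N)$, and (C3) holds.
\end{lemma}
\begin{proof}
Between the removals made by two consecutive balancing patches, at most $w=\Oh(r)$ arms are created. Consider the first $m$ balancing patches, and let $x_0,\ldots,x_{m-1}$ be their cuts, starting from the latest. Let $s_j$ be the number of arms that exist just before the patch at $x_j$ and contain one of $x_0,\ldots,x_j$.

At least $s_j-w$ of these arms existed before the patch at $x_{j+1}$ and survived it, so they do not contain $x_{j+1}$. One of $x_0,\ldots,x_j$ lies in at least a $1/(j+1)$ fraction of them. Since $x_{j+1}$ had maximum depth, $s_{j+1}\ge(s_j-w)(1+1/(j+1))$, that is,
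\[
\frac{s_j}{j+1}\le\frac{s_{j+1}}{j+2}+\frac{w}{j+1}.
\]
Together with $s_{m-1}\le w$, this gives $s_0\le w(1+1/2+\ldots+1/m)$. This bounds the maximum depth just before each balancing patch. At other times it is larger by at most $w$.

The window of a stored segment is the union of two arms created with it. Both still exist, because a patch destroying either would remove the segment. An arm belongs in this way to at most one segment per target. So a cut lies in the windows of $\Oh(r)\cdot\Oh(r\log N)$ segments.
\end{proof}

We keep the endpoints of the arms in a BST augmented with prefix sums and furthest right ends. It finds a deepest cut, or an arm containing a given cut, and handles insertions and deletions, all in $\Oh(\log N)$ time. A patch thus spends $\Oh(r\log^2N)$ time on arms, which is dominated by the time in Lemma~\ref{lem:profile}.

\section{Fully Dynamic Worst-Case Structure}\label{sec:dynamic}

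An internal node is created with empty covers and afterwards changes only by being \emph{touched} at a cut. When a point is inserted or deleted, we update its leaf and touch its ancestors, bottom-up, at its left cut. A node is \emph{ready} if it has been touched in this way for every update below it since its creation, and at least once at the left cut of every live point below it. The children of a touched node will always be ready or leaves, and each node will be touched $\Oh(N)$ times. We show by induction on the level that ready nodes satisfy (C1)--(C3). Only (C2) remains to be checked.

Let $B=r^8$, and let $S=\Oh(B\log N)$ be the bound from Lemma~\ref{lem:stale} below. Let $A$ be the smallest power of two that is at least $rS$. A scale $k$ is \emph{small} if $k\le4Ar\log^3r$, and \emph{large} otherwise. There are $\Oh(\log r)$ small scales, and $\Lambda=\Oh(\log r)$ for each of them.

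\paragraph{Small scales.}
A touch at $x$ patches every small scale at $x$. Deleting a point thus removes all segments of small scales that use it, so these covers contain only live points. If $\lis_u(I)\ge t$ for a ready node $u$, then $u$ has been patched at a cut in $I$. Its live points in $I$ have not changed since the last such patch, so Lemma~\ref{lem:patch} gives (C2). By Lemma~\ref{lem:profile}, the small scales cost $\Oh(r^2\log N\log^6r)$ per touch.

\paragraph{Large scales.}
Patching the large scales on every touch would cost further logarithmic factors, so we patch them rarely and in the background. We group the touches of a node into \emph{rounds} of $B$ consecutive touches, numbered from $0$. The rounds $p2^i,\ldots,(p+1)2^i-1$ form an \emph{epoch} of order $i$. We keep the $2^iB$ cuts touched in an epoch in a BST, with repetitions, and select every $B$-th of them in sorted order. The $2^i$ selected cuts are scheduled, one per round, for the next epoch of order $i$. Each round therefore has $\Oh(\log N)$ scheduled cuts.

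At the start of a round we take a \emph{snapshot} of the children's covers by copying $\Oh(r\log N)$ roots of persistent trees. During the round we use the snapshot to patch every large scale at every scheduled cut, working on private copies of the node's covers. This takes $\Oh(r^6\log^2N)=\Oh(B)$ time in total, so $\Oh(1)$ per touch. At the end of the round we \emph{publish} the new covers, again by copying roots. Together with the BSTs of the epochs, a touch spends $\Oh(r\log N)$ time on large scales.

\begin{lemma}\label{lem:stale}
Fix a large scale and a window $I$. Let $\tau$ be the time of the snapshot used by the last published patch with a cut in $I$, or the creation time of the node if there is no such patch. At most $S=\Oh(B\log N)$ touches after $\tau$ have their cuts in $I$.
\end{lemma}
\begin{proof}
Suppose that $z$ rounds have ended. The $p$-th epoch of order $i$ is settled if $(p+2)2^i\le z$, in which case all its selected cuts have been patched and published. A maximal settled epoch also satisfies $z<(p+4)2^i$, so there are at most two of each order. They contain all touches except for the last at most $2B$.

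If a settled epoch has at least $B$ touches in $I$, then one of its selected cuts is in $I$. This cut was patched using a snapshot taken after the epoch, so no touch of the epoch is later than $\tau$. Hence each of the $\Oh(\log N)$ maximal settled epochs contributes fewer than $B$ touches.
\end{proof}

For a large scale we have $S\le\Delta<t$. If a ready node has $\lis_u(I)\ge t$, then it has been touched more than $S$ times in $I$, so there is a published patch in $I$. At the time of its snapshot $\lis_u(I)$ was at least $t-S$, and Lemma~\ref{lem:patch} gives (C2).

\paragraph{Deleted points.}
Covers of large scales may contain deleted points, and repeated exchanges could collect many of them in one chain. To prevent this, every chain handled at a large scale is a sequence of \emph{bricks} of $A$ consecutive points, and bricks are never split. A chain read from a cover of a small scale is first trimmed to a length divisible by $A$. This loses fewer than $A\le\Delta$ points, which the proof of Lemma~\ref{lem:profile} absorbs. An exchange discards the at most two bricks that it would split, so it loses at most $\mu=2A\le\theta/2$ points. Concatenation and trimming to $k$ points preserve bricks. Bricks are determined by ranks in the chain, so they need no extra bookkeeping.

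\begin{lemma}\label{lem:bricks}
A brick in a published cover of a node on level $\ell$ contains at most $\ell S$ deleted points.
\end{lemma}
\begin{proof}
Consider the snapshot used to create the segment containing the brick. At that time, the points of the brick came either from a small scale of a child and were all live, or from a published brick of a child, with at most $(\ell-1)S$ deleted points. Every later deletion of one of them is a touch in the window of the segment. The segment was created by the last published patch in this window, so by Lemma~\ref{lem:stale} there are at most $S$ such touches.
\end{proof}

\paragraph{Maintaining the tree.}
We use a weight-balanced B-tree~\cite{AV} whose new nodes are prepared in the background, in the spirit of~\cite{WL}. The weight of a node is the number of leaves below it, including those of deleted points. Initially the tree is a path of length $h$, where $8^h>N+1$, ending in a dummy leaf of value $-\infty$. A new leaf is attached next to its predecessor by value, which we find in a separate BST. Leaves are never removed.

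Let $W=8^\ell$. We keep the weight of every node on level $\ell$ at most $5W/4$. When the weight of a node $u$ on level $\ell\ge1$ reaches $W$, we divide its children into a prefix and a suffix, each of weight within $5W/32$ of $W/2$. We create two \emph{shadow} nodes having these children. A new child joins the same shadow as its predecessor, and a child that splits is replaced in its shadow by both halves.

Each of the next $W/4$ updates below $u$ touches both $u$ and the appropriate shadow. It also advances a scan over the leaves below $u$ by five leaves, and for each of them touches its shadow at its left cut. After these updates both shadows are ready, and they replace $u$. Their weights are between $W/4$ and $29W/32$. It follows that every node has at most $(5W/4)/(W/32)=40$ children. The root never splits, and an update causes at most seven touches per level.

\begin{proof}[Proof of Theorem~\ref{th:main}]
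An update makes $\Oh(\log N)$ touches, each in $\Oh(r^2\log N\log^6r)$ time. Substituting $r=\Theta(\eps^{-1}\log N)$ gives the update time.

For a query, let $I$ be the window of the subarray and $L$ its LIS. As in~\cite{GJ}, we binary search over the targets, testing in $\Oh(\log N)$ time whether the cover of the root has a segment inside $I$. There are $\Oh(r\log N)$ targets, so we make $\Oh(\log r)$ tests. The test need not be monotone, but by (C2) it succeeds for all targets up to $L$. Hence, if $L>0$, we find a segment inside $I$ for some target $t>(1-1/r)L$. If we find none, we return $0$.

By (C1), Lemma~\ref{lem:bricks} and $A\ge rS$, the chain of this segment has at least
\[
z=\lceil(1-h/r)(1-h\beta)\,t\rceil
\]
live points. For a sufficiently large constant in the definition of $r$, we have $L\ge z\ge(1-\eps/2)L\ge L/(1+\eps)$. The chain has fewer than $2t=\Oh(z)$ points, so we can report $z$ live ones in $\Oh(z)$ time.
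\end{proof}

\section{Exact Structure}\label{sec:exact}

Let $Y$ consist of $-\infty$ and the values of all points inserted so far, stored in a BST. We divide the array into $\Oh(\sqrt N)$ \emph{blocks} of $\Oh(\sqrt N)$ consecutive elements. For each block boundary we maintain its \emph{profile} $\phi$, where $\phi(y)$ is the LIS of the preceding elements with values at most $y\in Y$. The last profile gives the answer.

A profile is nondecreasing with jumps of size one, and we store the set of its jumps in a persistent BST. Evaluating it, or changing it by one on an interval of $Y$, takes $\Oh(\log N)$ time. Appending an element of value $y$ increases the profile by one from $y$ up to, but excluding, its next jump. This is one step of the classical algorithm~\cite{Fre}.

For a block of $m$ elements, let $g(y,y')$ be the LIS of its elements with values in $(y,y']$. These are subarray queries on the inverse permutation, so they take $\Oh(\log N)$ time after $\Oh(m\log^2N)$ preprocessing~\cite{Tis,GGK}. The profiles $\phi$ before the block and $\phi'$ after it satisfy
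\begin{equation}\label{eq:transfer}
\phi'(y')=\max_{y\le y'}\bigl(\phi(y)+g(y,y')\bigr).
\end{equation}
The exchange of Lemma~\ref{lem:exchange}, with the axes swapped, shows that
\[
g(y_1,y_4)+g(y_2,y_3)\le g(y_1,y_3)+g(y_2,y_4)\qquad\text{for } y_1\le y_2\le y_3\le y_4.
\]
So if $y_2$ is at least as good as $y_1$ in \eqref{eq:transfer} for $y'=y_3$, it remains so for $y'=y_4$. In particular, the highest maximiser $\pi(y')$ is nondecreasing in $y'$, for any real-valued $\phi$.

\begin{lemma}\label{lem:block}
Given $\phi$, a block of $m$ elements can be preprocessed in $\Oh(m\log^2N)$ time for the following operation. If $\phi$ changes by $+1$ or $-1$ on an interval $J$ and remains nondecreasing, then $\phi'$ changes by the same amount on a possibly empty interval $J'$. We can find $J'$ and update the block in $\Oh(\log^3N)$ time.
\end{lemma}
\begin{proof}
The \emph{site} of an element of the block is the predecessor of its value in $Y$. As $\phi$ is nondecreasing, $\pi(y')$ is either $y'$ or the site of one of the $c$ elements with values at most $y'$. The scores of these sites in \eqref{eq:transfer} depend on $y'$ only through $c$, and adding a new value to $Y$ does not change them.

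We build a balanced binary tree over the sorted sites. Each node stores the smallest $c$ for which the best available site of its upper subtree is at least as good as the best site of its lower subtree. By the monotonicity above, the upper subtree then also wins for all larger $c$. We can thus find the highest best site of any subtree by one descent, and $\pi(y')$ in $\Oh(\log N)$ time. The number stored at a node is computed from its subtrees by binary search in $\Oh(\log^2N)$ time, which gives the preprocessing time. Adding a constant to $\phi$ on $J$ affects only the $\Oh(\log N)$ nodes that have sites both inside and outside $J$. We recompute them bottom-up in $\Oh(\log^3N)$ time.

To find $J'$, we first apply half of the change, which keeps $\phi$ nondecreasing. Let $\phi^-$ be the smaller of the old and the new profile. All scores for $\phi^-$ are integers. Hence adding one on $J$ increases $\phi'(y')$, necessarily by one, exactly when some maximiser for $\phi^-$ is in $J$. This happens exactly when $\pi(y')\in J$ for the half-changed profile. Since $\pi$ is nondecreasing, these $y'$ form an interval, which we find by two binary searches over $Y$. Then we apply the other half of the change.
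\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:exact}]
To insert or delete an element $p$, we split its block into the parts before and after $p$. We compute the profile before $p$ by appending the first part, element by element, to the stored profile. We preprocess the second part for the profile that precedes it before the update. The update changes this profile by one on an interval, determined by appending $p$. We propagate the change through the second part and all later blocks by Lemma~\ref{lem:block}, updating the stored profiles on the way. Finally, we rebuild $\Oh(1)$ neighbouring blocks so that every block has $\Theta(\sqrt N)$ elements, unless it is the only one. The total time is $\Oh(\sqrt N\log^3N)$.
\end{proof}

\section{Lower Bound}\label{sec:lower}

Consider a grid of cells with nonnegative integer weights. A \emph{route} is a sequence of cells of positive weight that is strictly increasing in both column and row. We encode the grid as an array by listing the columns from left to right, and the cells of each column by decreasing rows. A cell of weight $w$ becomes $w$ consecutive increasing elements. The values are ordered by increasing row, and within a row by decreasing column. An increasing subsequence then visits the cells of a route and can take each of them whole. So LIS equals the largest weight of a route. Changing a weight by one takes one update, whose index is computed in logarithmic time.

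\paragraph{Construction.}
We show how to multiply a fixed $\sigma\times\sigma^3$ Boolean matrix $M$ by a vector $v$. Let $G=\sigma(2\sigma+1)$. The grid has $R=2G+2\sigma^2$ rows. The $\sigma^2$ odd rows $y$ with $G<y\le G+2\sigma^2$ are called \emph{data rows}. From left to right, the grid consists of a frame, $\sigma$ gadgets, and another frame. We index the columns of $M$ and the entries of $v$ by pairs $(g,y)$ of a gadget and a data row.

A frame has $R$ columns. Its $y$-th column has weight $\lambda$ in row $y$ and zero elsewhere. A gadget has columns $1,\ldots,2\sigma$ followed by a \emph{terminal} column. Define
\begin{align*}
D_g(j,y)&=\begin{cases}M[j/2,(g,y+1)]&\text{if $j>0$ is even and $y+1$ is a data row},\\0&\text{otherwise},\end{cases}\\
V_g(y)&=\begin{cases}v[(g,y)]&\text{if $y$ is a data row},\\1&\text{if $y$ is even},\\0&\text{otherwise}.\end{cases}
\end{align*}
Let $w_j=3(2\sigma+1-j)$ and $w_*=6\sigma+3$. In row $y$ of gadget $g$, column $j$ has weight
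\[
w_j+D_g(j,y)-D_g(j-1,y-1),
\]
and the terminal column has weight $w_*+V_g(y)$. The parameter $\lambda$ acts as the price of a row, and it selects a row of $M$ in all gadgets at once.

\begin{lemma}\label{lem:gadget}
Let $1\le s\le\sigma$, $\lambda=w_{2s}$ and $b_s=(w_*-\lambda)+\sum_{j<2s}(w_j-\lambda)$. There is a route of weight above $\lambda R+\sigma(b_s+1)$ if and only if $(Mv)_s=1$.
\end{lemma}
\begin{proof}
Fix a route. For each gadget, take the total weight of its cells on the route, and subtract $b_s$ and $\lambda$ times the number of rows from the first to the last of these cells. Call the result the \emph{profit} of the gadget. These row ranges are disjoint, and the frames give at most $\lambda$ in each remaining row. So the weight of the route is at most $\lambda R+\sigma b_s$ plus the sum of the profits, with equality if the route uses every row.

A \emph{fault} of a gadget is an omitted column $j<2s$, an omitted terminal column, a used column $j$ with $2s<j\le2\sigma$, or an unused row in its range. The profit equals the sum of the $D$- and $V$-terms of the used cells, minus at least $3$ for each fault.

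Split the used nonterminal cells into maximal runs with consecutive columns and consecutive rows. The $D$-terms of a run telescope, so they sum to at most $1$. Each run except the first can be charged to a different fault. If the run starts in column $j>2s$, we charge that column. Otherwise we charge column $j-1$ if it is omitted, and an unused row just before the run if it is not. A gadget with $f\ge1$ faults therefore has profit at most $(f+1)+1-3f\le0$.

A gadget without faults uses columns $1,\ldots,j$ and the terminal column in consecutive rows, where $j\in\{2s-1,2s\}$. If its terminal cell is in row $y$, its profit is $D_g(j,y-1)+V_g(y)$. This equals $1$ when $y$ is even. It exceeds $1$ only when $j=2s$, $y$ is a data row, and $M[s,(g,y)]=v[(g,y)]=1$. So if $(Mv)_s=0$, the profits sum to at most $\sigma$.

Conversely, let $M[s,(g,y)]=v[(g,y)]=1$. We traverse all gadgets without faults and without skipping rows between them, so that gadget $g$ ends in row $y$. We use $j=2s$ in gadget $g$ and in gadget $g+1$ if it exists, and $j=2s-1$ in all others. Since $y$ is odd, all other terminal cells are in even rows. The cells fit in the grid because $G<y\le R-G$. We fill the remaining rows using the frames, and the profits sum to $\sigma+1$.
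\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:lower}]
The gadgets have $\Oh(\sigma^4)$ cells of weight $\Oh(\sigma)$, so the array has $n=\Theta(\sigma^5)$ elements. Its LIS is $\Oh(R\sigma)=\Oh(\sigma^3)$. Loading a new vector $v$ takes at most $\sigma^3$ updates. To compute $Mv$, we set $\lambda$ to $w_2,w_4,\ldots,w_{2\sigma}$ in turn and apply Lemma~\ref{lem:gadget} each time. Each step takes $12R$ updates and one query. Including the restoration of $\lambda$, a vector costs $\Oh(\sigma^3)$ operations.

Given an $m\times m$ instance of OMv, let $\sigma=\lceil m^{1/3}\rceil$. We pad the matrix with zeros, split it into $\lceil m/\sigma\rceil$ matrices of size $\sigma\times\sigma^3$, and build an array for each. Building the arrays and processing all $m$ vectors takes
\[
\Oh\bigl((m/\sigma)(\sigma^5+m\sigma^3)\bigr)=\Oh(m^3/\sigma)
\]
operations. Any amortised time $\sigma^{1-\Omega(1)}$ per operation would thus refute the conjecture. This rules out $\Oh(n^{1/5-\gamma})$.

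For a sufficiently small $\eps=\Theta(\sigma^{-3})$, rounding up a $(1+\eps)$-approximation gives the exact LIS. This rules out $\eps^{-1/3+\gamma}n^{o(1)}$. The operations do not depend on the answers, so the error of a randomised algorithm can be reduced by running $\Oh(\log m)$ independent copies.
\end{proof}

\section{Conclusions and Open Problems}

We have shown that LIS can be $(1+\eps)$-approximated in $\tOh(\min\{\eps^{-2},\sqrt n\})$ deterministic worst-case time per update. Under the OMv conjecture, neither the polynomial in $1/\eps$ nor the polynomial in $n$ can be avoided.

The optimal exponents remain open. With a polylogarithmic dependence on $n$, the exponent of $1/\eps$ is between $1/3$ and $2$. For exact LIS, the exponent of $n$ is between $1/5$ and $1/2$. For constant $\eps$, we do not know whether $\log^{4+o(1)}n$ can be reduced to $\Oh(\log n)$. Every touch in our structure writes tables with $\Theta(r^2)$ entries, so going below $\eps^{-2}\log^3n$ would require a more compact representation of these tables together with their chains.

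\end{document}
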